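# The fluctuation formula for one-cut β-ensembles with arbitrary weights: universality for β < 2 and its failure for β ≥ 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a smooth one-cut potential, the limiting covariances of the power traces of a β-ensemble depend only on β and on the support of the spectral density. We determine the values of β for which this remains true when all assumptions on the potential are dropped. For $0<\beta<2$ we prove the covariance formula and the central limit theorem for arbitrary $N$-dependent reference measures. We require only that the eigenvalues stay near an interval and that their mean density does not degenerate on it. For every $\beta\ge2$ the same statement is false. As applications we obtain, for $\beta<2$, the central limit theorem for every weight that is positive almost everywhere on an interval, and for the Coulomb gas on a lattice.

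## I. Introduction

One of the first surprises in Random Matrix Theory is that the trace of a polynomial in a large Gaussian matrix fluctuates at order one. A second is that these fluctuations hardly depend on the model. The usual explanation is electrostatic: the eigenvalues behave as a conductor, and the response of a conductor depends only on its shape. It is natural to ask what makes the gas a conductor, and whether an external field can stop it from being one.

We study this question for the law
$$
d\mathbb P=\frac1{N!\,Z_N(\nu_N)}\,|\Delta(\lambda)|^\beta\prod_{i=1}^N d\nu_N(\lambda_i),\qquad \Delta(\lambda)=\prod_{i<j}(\lambda_j-\lambda_i).\tag{1}
$$
Here $\nu_N$ is any finite measure on a fixed compact interval $\Lambda$, with at least $N$ points in its support. The classical choice is $d\nu_N=e^{-\beta NV}dx$. For convex $V$ with equilibrium support $[a,b]$, Cunden, Mezzadri and Vivo [1] derived from the smoothed two-point kernel [2–4] the formula
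$$
\sum_{k,l\ge0}z^k\zeta^l\lim_{N\to\infty}\mathrm{Cov}\Big(\sum_i\lambda_i^k,\sum_i\lambda_i^l\Big)
=\frac1\beta\frac{z\zeta}{(z-\zeta)^2}\left[\frac{2abz\zeta-(a+b)(z+\zeta)+2}{2\sqrt{(1-az)(1-bz)(1-a\zeta)(1-b\zeta)}}-1\right].\tag{2}
$$
They expected the right hypothesis to be the stability of the cut under analytic perturbations of $V$.

We show that for $\beta<2$ no hypothesis on the form of $\nu_N$ is needed. The weight may be merely measurable, and it may oscillate on the scale of the eigenvalue spacing in a way tuned to each $N$. It is enough that the mean density of the gas fills $[a,b]$ in a non-degenerate way. We also show that this fails for every $\beta\ge2$. The orthogonal ensembles ($\beta=1$) are therefore more universal than the unitary and symplectic ones.

For general β, the central limit theorem was first proved by Johansson [5]. It was extended in [6, 7], and then to potentials with finitely many derivatives in [8, 9]. Some test functions in critical cases are also covered by [8]. These proofs use loop equations or transport maps, and they differentiate the weight. The recent monograph [10] records the problem of minimal assumptions as open. On a lattice, loop equations are available once $|x-y|^\beta$ is replaced by a ratio of Gamma functions [10, 11], but none are known for the Coulomb interaction itself at general β.

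For $\beta=2$, Breuer and Duits [12] reduced the problem to the asymptotics of recurrence coefficients. Through Rakhmanov's theorem [13] this covers every fixed weight that is positive almost everywhere. The threshold we find agrees with the renormalization group picture of Schmid and of Kane and Fisher [15]. For the related discrete Gaussian chain, insensitivity to the lattice was proved at high temperature by Garban [16].

Our proof uses no loop equations. We write the gas as a mixture of $\beta=2$ ensembles with random weights, using the moments of Gaussian multiplicative chaos [17], and we read the random weight as a noisy observation of the gas, as in stochastic localization [18]. The main new step shows that the noise makes the associated Jacobi matrices reflectionless, which is the property behind Remling's form of Rakhmanov's theorem [14]. This identifies a Gaussian component of the fluctuations. We remove the remainder using Lorentzian polynomials [19, 20].

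Section II collects facts valid for all weights. Section III states and proves the main theorems, Section IV gives the applications, and Section V lists open problems. Two technical estimates are proved in the appendices.

## II. The 2D Coulomb gas with an arbitrary weight

We write $\nu=\nu_N$, $\omega=\{\lambda_1,\dots,\lambda_N\}$ and
$$
\xi_f=\sum_i f(\lambda_i)-\mathbb E\sum_i f(\lambda_i),\qquad P(z)=\prod_i(z-\lambda_i),\qquad s(z)=\sum_i\frac1{\lambda_i-z}.
$$
For a complex variable, $\mathrm{Var}\,Y=\mathbb E|Y-\mathbb EY|^2$.

The ordered particles have density proportional to $\prod_{i<j}(\lambda_j-\lambda_i)_+^\beta$ with respect to $\nu^{\otimes N}$. Each factor is totally positive of order two. Hence the particles are *associated*: increasing functions of them are positively correlated [21].

**Lemma 1.** *Let $\beta>0$. If $f$ is real and $L$-Lipschitz, then $\mathbb Ee^{\xi_f}\le e^{C(L+L^2)}$, where $C$ depends only on β and Λ. In particular $\mathbb E|\xi_f|^q\le C_qL^q$.*

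*Proof.* We may take $\Lambda=[-1,1]$. We may also assume that ν has more than $N$ support points, since otherwise $\xi_f=0$. Put $\phi(x)=\beta\log\frac{2+x}{2-x}$ and $\Phi(t)=\log\mathbb Ee^{t\xi_\phi}$.

Let $x_0<\dots<x_N$ be the $(N+1)$-particle ensemble with measure $e^{t\phi}(2-x)^{-\beta}\nu$. Given $x_N$, the other particles have reference measure $e^{t\phi}\nu$ times the nonincreasing function $(x_N-x)_+^\beta(2-x)^{-\beta}$. Given $x_0$, they have reference measure $e^{(t+1)\phi}\nu$ times the nondecreasing function $(x-x_0)_+^\beta(2+x)^{-\beta}$. By association,
$$
\Phi'(t+1)-\Phi'(t)\le\mathbb E[\phi(x_N)-\phi(x_0)]\le\beta\log9 .
$$
Since Φ is convex and $\Phi(0)=\Phi'(0)=0$, we get $\Phi(t)\le C(|t|+t^2)$.

If $f$ is nondecreasing and $t=L/\beta$, then $t\phi-f$ is nondecreasing too. Association and Jensen's inequality give $\mathbb Ee^{\pm\xi_f}\le e^{\Phi(\pm t)}$. A general $f$ is a difference of two such functions, and Cauchy–Schwarz concludes. ∎

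**Lemma 2.** *Let $0<\beta\le2$ and let ν be finitely supported. For $z,z'$ off its support put $\mathcal R(z,z')=|z-z'|^\beta\,\mathbb E|P(z)P(z')|^\beta$, and extend $\mathcal R$ bilinearly to measures. Then, for finitely supported $\sigma,\sigma'\ge0$,*
$$
\mathcal R(\sigma,\sigma)\,\mathcal R(\sigma',\sigma')\le\mathcal R(\sigma,\sigma')^2.\tag{3}
$$
*Moreover, for every set $B$ and every non-real $z$,*
$$
\mathrm{Var}\,|\omega\cap B|\le\mathbb E|\omega\cap B|,\qquad \mathrm{Var}\,s(z)\le C_\beta(\mathrm{Im}\,z)^{-2}.\tag{4}
$$

*Proof.* We use the following results of Brändén and Huh [19, Section 2]; see also [20]. Let $F$ be a homogeneous multi-affine polynomial of degree $n$, in which every square-free monomial of degree $n$ has a positive coefficient. Suppose that each derivative of order $n-2$ is a quadratic form with at most one positive eigenvalue. Then $\log F$ is concave on the positive orthant, and the Hessian of $F$ has at most one positive eigenvalue on the closed orthant.

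For a finite $Y\subset\mathbb C$ take
$$
F_n(w)=\sum_{E\subset Y,\ |E|=n}|\Delta(E)|^\beta\prod_{x\in E}w_x .
$$
The quadratic forms in question have matrices $d_xd_y|x-y|^\beta$. They have at most one positive eigenvalue, because $|x-y|^\beta$ is conditionally negative definite for $\beta\le2$ (Schoenberg's theorem).

Evaluate the Hessian of $F_{N+2}$ at $w_x=\nu(\{x\})$. Its block indexed by the points off the support is $Z_N\mathcal R$, and (3) follows. Log-concavity of $F_N$ shows that $t\mapsto\log\mathbb E(1+t)^{|\omega\cap B|}$ is concave, which gives the first bound in (4).

For the second bound, apply (3) with reference measure $|x-z|^{-\beta}|x-z'|^{-\beta}\nu$, and with $\sigma=\delta_z+\delta_{\bar z}$ and $\sigma'=\delta_{z'}+\delta_{\bar z'}$. Writing $D=\beta\log|P(z')/P(z)|$, we find
$$
\mathbb Ee^{D}\,\mathbb Ee^{-D}\le\frac{(|z-z'|^\beta+|z-\bar z'|^\beta)^2}{|z-\bar z|^\beta|z'-\bar z'|^\beta}.
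$$
So $\mathrm{Var}\,D\le C$ on the circle $|z'-z|=|\mathrm{Im}\,z|/2$. The first Fourier coefficient of $D$ on this circle is a constant multiple of $(\mathrm{Im}\,z)\,s(z)$. ∎

Now let $\beta<2$ and put $\gamma=\sqrt{2-\beta}$. Suppose that the support $S$ of ν lies in $[-2,2]$ and that its points are at least $\eta$ apart, where $\eta\le1$. On signed measures of finite energy in the disc $|z|\le5$, the form
$$
\mathcal I(\sigma,\sigma')=\iint\log\frac{10}{|z-z'|}\,d\sigma(z)\,d\sigma'(z')
$$
is positive definite. Let $X_0$ be the centred Gaussian field with covariance $\mathcal I$, independent of ω. Let $\sigma_x$ be the uniform probability measure on the circle of radius $\eta/2$ about $x\in S$. The *observed field* is
$$
X(\sigma)=X_0(\sigma)+\gamma\sum_{x\in\omega}\mathcal I(\sigma,\sigma_x).
$$

**Lemma 3.** *Given $X$, the configuration ω is a $\beta=2$ ensemble with reference measure $M(\{x\})=e^{\gamma X(\sigma_x)}\nu(\{x\})$.*

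*Proof.* By Newton's theorem, $\mathcal I(\sigma_x,\sigma_y)=\log\big(10/\max\{|x-y|,\eta/2\}\big)$ for $x,y\in S$. By the Cameron–Martin formula, the density of $X$ given ω, relative to $X_0$, is a constant times $|\Delta(\omega)|^{\gamma^2}\prod_{x\in\omega}e^{\gamma X(\sigma_x)}$. Bayes' formula concludes, since $\beta+\gamma^2=2$. ∎

## III. Main Result

Let $\bar\rho_N$ be the density of the absolutely continuous part of the mean empirical measure $\mathbb E[N^{-1}\sum_i\delta_{\lambda_i}]$. Let $p_x=\mathbb P(x\in\omega)$. We express the one-cut property, for an interval $[a,b]\subset\Lambda$ with $a<b$, through the following conditions.

**(H1)** For every $\varepsilon>0$, all particles lie in $[a-\varepsilon,b+\varepsilon]$ with probability tending to one.

**(H2)** $\liminf_N\int_B\min\{\bar\rho_N,1\}\,dx>0$ for every Borel set $B\subset[a,b]$ of positive measure.

For lattice gases, (H2) is replaced by:

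**(H2′)** The support points of $\nu_N$ are at least $c_0/N$ apart, for some $c_0>0$. Every weak limit point of $N^{-1}\sum_xp_x(1-p_x)\delta_x$ has a density that is positive a.e. on $[a,b]$.

**Theorem 1.** *Let $0<\beta<2$. Let $(\nu_N)$ be any sequence of measures satisfying (H1) and either (H2) or (H2′). Then, for every real $f\in C^1(\Lambda)$, the statistic $\xi_f$ converges in law and with all moments to a centred Gaussian of variance*
$$
\frac1{2\beta}\sum_{k\ge1}kf_k^2,\qquad\text{where}\quad f\Big(\frac{a+b}2+\frac{b-a}2\cos\theta\Big)=\sum_{k\ge0}f_k\cos k\theta .\tag{5}
$$
*In particular, (2) holds.*

**Theorem 2.** *Let $\beta\ge2$ and $\varepsilon>0$. Along a sequence $N\to\infty$ there are smooth positive weights on $[a,b]=[-1,1]$ that satisfy (H1) and (H2), and for which $\mathrm{Var}\sum_i\lambda_i\le\varepsilon$. The value predicted by (2) is $1/(2\beta)$.*

*Remark.*

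1. The density $\bar\rho_N$ need not converge, and there need not be an equilibrium measure.
2. One cannot replace (H2) by weak convergence of the mean empirical measure to a positive density. If $\nu_N$ consists of $N$ equally spaced atoms, nothing fluctuates.
3. Formula (5) contains (2). On $[-1,1]$, with $z=2w/(1+w^2)$ and the Chebyshev polynomials $T_k$, one has $(1-zx)^{-1}=(1-z^2)^{-1/2}\big(1+2\sum_kw^kT_k(x)\big)$. So the covariance of two such statistics is $\frac2\beta ww'(1-ww')^{-2}(1-z^2)^{-1/2}(1-z'^2)^{-1/2}$, which is (2) with $\zeta=z'$.
4. The threshold has a heuristic explanation, which we do not use. Density oscillations at the mean spacing have scaling dimension $2/\beta$. The effect of a periodic potential on $\ell$ consecutive particles should therefore scale like $\ell^{1-2/\beta}$.

We prove Theorem 1 in Subsections A–E and Theorem 2 in Subsection F.

### A. Reduction to finitely many sites

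Take $[a,b]=[-1,1]$. By Lemma 1 it suffices to show that every subsequence has a further subsequence along which the variables $\xi_k=\xi_{T_k}$ converge in law to independent centred Gaussians of variance $k/(2\beta)$.

Choose $\varepsilon_N\to0$ slowly and restrict $\nu_N$ to $[-1-\varepsilon_N,1+\varepsilon_N]$. By (H1) this changes the law by $o(1)$ in total variation.

Under (H2′), choose a separation constant η for which $N\eta\le1$ is independent of $N$. Under (H2), replace $\nu_N$ by its image under rounding down to the grid $\eta\mathbb Z$. For fixed $N$ and $\eta\to0$, continuity of Δ shows that the total variation distance between the new ensemble and the rounded old one tends to zero. Choose $\eta=\eta_N$ so small that both this distance and $N\eta$ tend to zero.

The centred statistics have bounded moments before and after these changes, by Lemma 1. Their limit laws are therefore unaffected.

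The support $S$ is now finite and η-separated. Put
$$
q_x=\min\{p_x/(N\eta),\,1-p_x\}.
$$
Along a subsequence,
$$
\eta\sum_{x\in S}q_x\delta_x\to g(x)\,dx\ \text{ weakly},\qquad g>0\text{ a.e. on }[-1,1].\tag{6}
$$
Under (H2′) this follows from $q_x\ge p_x(1-p_x)$. Under (H2) it follows because $q_x\ge\frac12\min\{p_x/(N\eta),1\}$ outside a set of at most $2N=o(1/\eta)$ sites. In particular $|S|-N\to\infty$.

### B. The transmission function

For $z=x+iy$ with $y>0$, define
$$
\tau(z)=4y^2\,\mathrm{Var}\big(s(z)\mid X\big).
$$
By Lemma 3 this is a function of $M$. We will see in (10) that it is a transmission coefficient.

Put $u(\lambda)=(\lambda-z)/(\lambda-\bar z)$. Let $\partial_t,\bar\partial_t$ denote derivatives along the deformation $M\mapsto e^{tu+\bar t\bar u}M$. Let $\kappa=\partial_t^2\log Z_N$, where $Z_N$ is the $\beta=2$ partition function.

**Lemma 4.** *We have $0<\tau\le1$, and there is a function $A(z)\in[0,2]$ such that*
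$$
-y^2\nabla^2\tau^{1/4}\ge\tfrac18\tau A,\qquad \bar\partial_t^2\kappa\ge2\tau(1-\tau)-\tau A,\qquad|\kappa|\le\tfrac12\tau A.\tag{7}
$$

*Proof.* The points $u_i=u(\lambda_i)$ form a $\beta=2$ ensemble on the unit circle. Let $\alpha_n$ be the Verblunsky coefficients of its reference measure, let $\varrho_n^2=1-|\alpha_n|^2$, and set $A=|\alpha_N|^2+|\alpha_{N-2}|^2$.

In the basis of orthonormal polynomials, multiplication by $u$ has the matrix [22, Section 4.1]
$$
U_{kl}=-\bar\alpha_l\alpha_{k-1}\varrho_k\cdots\varrho_{l-1}\ \ (k\le l),\qquad U_{l+1,l}=\varrho_l,\qquad U_{kl}=0\ \ (k>l+1).
$$
Let Π be the projection on polynomials of degree less than $N$. The covariance of $\sum f_1(u_i)$ and $\sum f_2(u_i)$, without complex conjugation, is $\mathrm{tr}\,\Pi f_1(1-\Pi)f_2\Pi$. Write $\mathsf p_k=\sum_iu_i^k$ and $d=U_{NN}+U_{N-1,N-1}$, so that $|d|^2\le2A$. Reading off the entries gives
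$$
\tau=\mathrm{Var}\,\mathsf p_1=\varrho_{N-1}^2,\qquad\kappa=-\tau\bar\alpha_N\alpha_{N-2},
$$
$$
\mathrm{Cov}(\mathsf p_2,\bar{\mathsf p}_1)=\tau d,\qquad\mathrm{Var}\,\mathsf p_2=\tau(2-A+|d|^2).
$$
This proves the bounds on τ and κ.

At a nearby point $z'$, with coordinate $\zeta=u(z')$, we have $\tau(z')=(1-|\zeta|^2)^2\,\mathrm{Var}(\mathsf p_1+\bar\zeta\mathsf p_2+\cdots)$. Hence at $\zeta=0$,
$$
|\partial_\zeta\log\tau|=|d|,\qquad\partial_\zeta\bar\partial_\zeta\log\tau=-A .
$$
At that point $\partial_\zeta\bar\partial_\zeta=y^2\nabla^2$. Therefore $-y^2\nabla^2\tau^{1/4}=\frac14\tau^{1/4}(A-|d|^2/4)\ge\frac18\tau A$.

Finally, let $D_n$ be the $n\times n$ Toeplitz determinant of the circle measure. Then $\varrho_{n-1}^2=D_{n+1}D_{n-1}/D_n^2$, and the variance formula gives $\partial_t\bar\partial_t\log D_n=\varrho_{n-1}^2$. We obtain the Toda equation (cf. [23])
$$
\partial_t\bar\partial_t\log\tau=\varrho_N^2+\varrho_{N-2}^2-2\tau=2(1-\tau)-A .
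$$
It remains to note that $\bar\partial_t^2\kappa=\partial_t\bar\partial_t\tau\ge\tau\,\partial_t\bar\partial_t\log\tau$. ∎

Thus $\tau^{1/4}$ is a superharmonic function on the upper half-plane with values in $(0,1]$. Evaluate its Riesz decomposition at $2i$. The Green function with pole at $2i$ is at least $cy$ on $[-1,1]\times(0,1]$, so (7) gives the deterministic sum rule
$$
\int_0^1\frac{dy}y\int_{-1}^1\tau A\,dx\le C .
$$

We now use the noise. Let $|x|\le1$ and $\eta\le y\le1$. On the circle $z+\frac y2e^{i\theta}$, the measures $\cos\theta\,d\theta/\pi$ and $-\sin\theta\,d\theta/\pi$ are orthonormal for $\mathcal I$. Their exterior potentials are the real and imaginary parts of $y/(2(\lambda-z))=(\bar u(\lambda)-1)/(4i)$. Hence, up to a term that does not depend on $\lambda\in S$,
$$
\gamma X_0(\sigma_\lambda)=t\,u(\lambda)+\bar t\,\bar u(\lambda)+X_1(\lambda).
$$
Here $t$ is a rotation-invariant complex Gaussian with $\mathbb E|t|^2=\gamma^2/32$, independent of $(X_1,\omega)$.

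Integrating by parts twice in $t$ gives $\mathbb E\,\bar\partial_t^2\kappa=\mathbb E[t^2\kappa]/(\mathbb E|t|^2)^2$. By (7) and Cauchy–Schwarz,
$$
\mathbb E[\tau(1-\tau)]\le C_\beta\,\big(\mathbb E[\tau A]\big)^{1/2}.
$$
This is the step that needs $\beta<2$ strictly. Together with the sum rule, it yields
$$
\int_\eta^1\frac{dy}y\Big(\int_{-1}^1\mathbb E[\tau(1-\tau)](x+iy)\,dx\Big)^2\le C_\beta .\tag{8}
$$
So at most scales, τ is close to either $0$ or $1$.

### C. The transmission is perfect

The value $0$ is excluded by an estimate on the scale of the particle spacing. It is proved in Appendix A.

**Proposition 5.** *Assume (6). For every $\varepsilon>0$ there are $K,\delta>0$ and functions $0\le g_N\le2$ on $[-2,2]$, converging weakly to $g$, such that for large $N$*
$$
\int g_N(x)\,\mathbb P\big(\tau(x+iK/N)<\delta\big)\,dx\le\varepsilon .
$$

Put $h=K/N$ and $b_N=g_N\mathbf 1\{\tau(\cdot+ih)<\delta\}$. Let $k_y$ be the Poisson kernel of the half-plane. Superharmonicity gives
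$$
\tau^{1/4}(x+iy)\ge\tfrac12\delta^{1/4}\,k_{y-h}*(g_N-b_N)(x).
$$
Since $\mathbb E\|b_N\|_1\le\varepsilon$, Markov's inequality gives, with $\delta_1=\delta\varepsilon^2/16$,
$$
\limsup_N\int_{-1}^1\mathbb P\big(\tau(x+iy)<\delta_1\big)\,dx\le\big|\{x\in[-1,1]:k_y*g\le2\sqrt\varepsilon\}\big|+\sqrt\varepsilon .
$$
For all $y$ below some $y_0$, the right side is at most
$$
\varepsilon_1=|\{x\in[-1,1]:g\le2\sqrt\varepsilon\}|+2\sqrt\varepsilon .
$$
By (6), $\varepsilon_1\to0$ as $\varepsilon\to0$.

Next use $1-\tau\le\mathbf 1\{\tau<\delta_1\}+\tau(1-\tau)/\delta_1$, and average over $y\in[y_1,y_0]$ with respect to $dy/y$. By (8),
$$
\limsup_N\min_{y_1\le y\le y_0}\int_{-1}^1\mathbb E[1-\tau(x+iy)]\,dx\le\varepsilon_1+\frac{C}{\delta_1\sqrt{\log(y_0/y_1)}} .
$$
We may take ε, then $y_0$, then $y_1$ as small as we like. So there is a sequence $y_N\to0$ such that
$$
\int_{-1}^1\big(1-\tau(x+iy_N)\big)\,dx\to0\quad\text{in probability.}\tag{9}
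$$

**Lemma 6.** *Let $M_N$ be measures on $[-1-o(1),1+o(1)]$ for which the integral in (9) tends to zero. Then, at any fixed distance from the index $N$, the off-diagonal entries of their Jacobi matrices tend to $\frac12$ and the diagonal entries tend to $0$.*

*Proof.* Cut the Jacobi matrix $J$ after its $N$th row and column. Let $a_*$ be the entry removed, and let $G_-(z),G_+(z)$ be the resolvent entries of the two blocks next to the cut. We have $\mathrm{Var}\,s(z)=\|(1-\Pi)(J-z)^{-1}\Pi\|_{HS}^2$, so the Schur complement formula gives
$$
\tau=\frac{4a_*^2\,\mathrm{Im}\,G_+\,\mathrm{Im}\,G_-}{|1-a_*^2G_+G_-|^2}.\tag{10}
$$

Take any entrywise limit of these matrices, recentred at the cut. It is a two-sided Jacobi matrix of norm at most one, and (10) passes to the limit. By superharmonicity, the limit of $\tau^{1/4}$ is at least the harmonic measure of $[-1,1]$. So $a_*>0$, and τ has boundary value $1$ on $(-1,1)$.

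The Herglotz functions $m_+=a_*^2G_+$ and $m_-=-1/G_-$ satisfy
$$
1-\tau=\frac{|m_++\overline{m_-}|^2}{|m_++m_-|^2}.
$$
Hence $m_+=-\overline{m_-}$ a.e. on $[-1,1]$, that is, the limit is reflectionless.

The rest is standard. The function $-1/(m_++m_-)$ is a diagonal resolvent entry. So the argument of $m_++m_-$ equals $\pi$, $\pi/2$ and $0$ on $(-\infty,-1)$, $(-1,1)$ and $(1,\infty)$ respectively. Therefore $m_++m_-=\sqrt{z^2-1}$. The representing measures of $m_\pm$ are then absolutely continuous, and their densities are equal. This gives $m_\pm=\frac12(\sqrt{z^2-1}\mp z)$, which identifies the limit. ∎

### D. The Gaussian component

Breuer and Duits [12, Corollary 2.2] proved that when the recurrence coefficients converge as in Lemma 6, the centred statistics of $T_1,T_2,\dots$ in the $\beta=2$ ensemble converge to independent Gaussians of variance $k/4$. By (9), the conditional law of $(\xi_k-\mathbb E[\xi_k\mid X])_k$ given $X$ therefore converges to this Gaussian law in probability.

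Consider the ellipse $z=\frac12(w+w^{-1})$, $w=re^{i\theta}$. Let $r\downarrow1$ slowly enough that it encloses the supports of all the $\sigma_x$, and let $\sigma^k=kr^k\cos k\theta\,d\theta/2\pi$ on it. For $v$ inside the ellipse,
$$
\log|2(z-v)|=\log|w|-\sum_{k\ge1}\frac2k\mathrm{Re}\big(w^{-k}T_k(v)\big).\tag{11}
$$
It follows that $\mathcal I(\sigma^k,\sigma_x)=T_k(x)$ and $\mathcal I(\sigma^k,\sigma^l)\to\frac k2\delta_{kl}$.

Thus $Y_k=X_0(\sigma^k)+\gamma\xi_k$ is a function of $X$. So is $m_k^{(N)}=\frac2\beta\big(\mathbb E[\xi_k\mid X]-\frac\gamma2Y_k\big)$, which is centred and has bounded variance. Since $1-\gamma^2/2=\beta/2$,
$$
\frac\beta2\xi_k-\frac\gamma2X_0(\sigma^k)=\big(\xi_k-\mathbb E[\xi_k\mid X]\big)+\frac\beta2m_k^{(N)} .
$$
The two families on the left are independent. The two on the right are asymptotically independent.

Pass to a subsequence along which $(m_k^{(N)})\to(m_k)$ in law, and divide characteristic functions. Since $\frac4{\beta^2}\big(\frac k4-\frac{\gamma^2k}8\big)=\frac k{2\beta}$, we obtain
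$$
(\xi_k)\to(\mathcal N_k+m_k)\quad\text{in law}.\tag{12}
$$
Here the $\mathcal N_k$ are independent centred Gaussians of variance $k/(2\beta)$, and they are independent of $(m_k)$.

### E. The remainder vanishes

By Lemma 1, $\mathbb Em_k^2\le Ck^4$. Hence
$$
\mathcal M(\zeta)=-\sum_{k\ge1}\frac2k\,m_k\,\mathrm{Re}\,\zeta^k
$$
is a centred random harmonic function on the unit disc, with $\mathcal M(\bar\zeta)=\mathcal M(\zeta)$.

Put $z=\frac12(\zeta+\zeta^{-1})$. By (11), (12) and Lemma 1, the centred field $\log|P(z)|$ converges to $\mathcal G(\zeta)+\mathcal M(\zeta)$, together with all its joint exponential moments. The field $\mathcal G$ is Gaussian and independent of $\mathcal M$, with covariance
$$
-\frac1\beta\log|(1-\zeta\zeta')(1-\zeta\bar\zeta')| .
$$
Note also that $|z-z'|=|\zeta-\zeta'||1-\zeta\zeta'|/|2\zeta\zeta'|$.

Now pass to the limit in (3). Factors that depend on a single point can be absorbed into σ and σ′. We may also multiply ν beforehand by finitely many powers of $|x-z_j|$. We conclude that, for every finite linear combination $\mathcal L$ of values of $\mathcal M$, inequality (3) holds for the kernel
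$$
\mathsf d(\zeta,\zeta')^\beta\;\mathbb E\,e^{\beta\mathcal M(\zeta)+\beta\mathcal M(\zeta')+\mathcal L},\qquad\mathsf d(\zeta,\zeta')=\Big|\frac{\zeta-\zeta'}{1-\zeta\bar\zeta'}\Big|\le1 .\tag{13}
$$

We first show that $\mathcal M$ has boundary values. Take $\zeta=re^{i\theta}$ with $r\ge\frac12$, take $\zeta'=i/2$, and put $D=\beta(\mathcal M(\zeta)-\mathcal M(\zeta'))$. Choose
$$
\sigma=\delta_\zeta+\delta_{\bar\zeta},\qquad\sigma'=\delta_{\zeta'}+\delta_{\bar\zeta'},\qquad\mathcal L=kD-\beta\mathcal M(\zeta)-\beta\mathcal M(\zeta').
$$
Since $\mathsf d(\zeta,\bar\zeta)\ge r|\sin\theta|$, we get
$$
\mathbb Ee^{(k+1)D}\,\mathbb Ee^{(k-1)D}\le C|\sin\theta|^{-\beta}\big(\mathbb Ee^{kD}\big)^2 .
$$
As $\mathbb Ee^{\pm D}\ge1$, induction gives $\mathbb Ee^{kD}\le(C|\sin\theta|^{-\beta})^{k^2}$ for all integers $k$, uniformly in $r$.

In particular $\int\mathbb E\,\mathcal M(re^{i\theta})^2d\theta$ is bounded. By Parseval's identity, $\mathcal M(re^{i\theta})$ converges in $L^2(d\mathbb P\,d\theta)$, as $r\to1$, to a limit $\mathcal M_\theta$.

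Choose $r_j\to1$ so fast that two things hold. First, $\mathcal M(r_je^{i\theta})\to\mathcal M_\theta$ in $L^2(d\mathbb P)$ for a.e. θ. Second, $\mathsf d(r_j,r_l)\to1$ as $j\ne l$ tend to infinity. By the moment bound, $e^{\beta\mathcal M(r_je^{i\theta})}$ also converges in $L^2(d\mathbb P)$.

Apply (3) to the kernel (13) with $\mathcal L=0$ and
$$
\sigma=\frac1n\sum_{j=n+1}^{2n}\delta_{r_je^{i\theta}},\qquad\sigma'=\frac1n\sum_{j=n+1}^{2n}\delta_{r_je^{i\theta'}} .
$$
Letting $n\to\infty$ gives, for a.e. $\theta,\theta'$,
$$
\mathbb Ee^{2\beta\mathcal M_\theta}\,\mathbb Ee^{2\beta\mathcal M_{\theta'}}\le\big(\mathbb Ee^{\beta\mathcal M_\theta+\beta\mathcal M_{\theta'}}\big)^2 .
$$
This forces equality in Cauchy–Schwarz, so $\mathcal M_\theta-\mathcal M_{\theta'}$ is deterministic. Being centred, it is zero. Thus $\mathcal M_\theta$ does not depend on θ, and every $m_k$ vanishes. By (12), Theorem 1 is proved. ∎

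### F. Proof of Theorem 2

We first pin a gas on the circle. Let $0<c<1$, and consider $N$ points $u_i$ on the unit circle with density proportional to $|\Delta(u)|^\beta\prod_i|1-cu_i^N|^{-\beta}$. We claim that
$$
|\mathbb E\,u_1\cdots u_N|\ge c\qquad\text{for }\beta\ge2.\tag{14}
$$

We use a Jack polynomial expansion, as in [25]. The following facts are in [24, Section VI.10]. The monic Jack polynomials $J_\mu$ with parameter $2/\beta$ are orthogonal on the torus for the weight $|\Delta|^\beta$. They satisfy $u_1\cdots u_NJ_\mu=J_{\mu+1}$, where $\mu+1$ is obtained by adding one to each of the $N$ parts. They also satisfy the Cauchy identity
$$
\Psi(u):=\prod_{i,j=1}^N(1-u_iy_j)^{-\beta/2}=\sum_\mu b_\mu J_\mu(u)J_\mu(y),
$$
where $b_\mu>0$ and, by the hook formula for $b_\mu$,
$$
\frac{b_{\mu+1}}{b_\mu}=\prod_{i=1}^N\frac{\mu_i+\frac\beta2(N-i)+\frac\beta2}{\mu_i+\frac\beta2(N-i)+1}.
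$$
Let the $y_j$ be the $N$th roots of $c$. Our density is then proportional to $|\Delta|^\beta|\Psi|^2$, and orthogonality gives
$$
|\mathbb E\,u_1\cdots u_N|=c\,\frac{\sum_\mu b_{\mu+1}b_\mu|J_\mu(y)|^2\|J_\mu\|^2}{\sum_\mu b_\mu^2|J_\mu(y)|^2\|J_\mu\|^2}.
$$
For $\beta\ge2$ we have $b_{\mu+1}\ge b_\mu$, which proves (14).

We now pass to an interval. Fix a small $\ell>0$, put $c=1-\ell^4$, and parametrize an arc Γ by $u=(1+i\ell x)/(1-i\ell x)$, $x\in[-1,1]$. Condition on the labels and positions of the particles outside Γ. In the variable $x$, the remaining $n$ particles form an ensemble (1) on $[-1,1]$ with a smooth positive weight. Let $\Theta=\sum_i2\arctan(\ell x_i)$.

For large $N$ we can choose the exterior configuration so that the conditional ensemble has three properties.

1. $|\mathbb Ee^{i\Theta}|\ge1-2\ell^4$. By (14) and Markov's inequality, this holds with probability at least $\frac12$.
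2. The ratio $n/N$ tends to $|\Gamma|/2\pi$, and the mean empirical measure tends to the uniform law on Γ. This holds with probability tending to one. Indeed, a weight bounded above and below does not affect the large deviation principle at speed $N^2$ for the circular ensemble.
3. The density relative to the uniform law on $\Gamma^n$ is at most $e^{C'N}$. The unconditioned density is at most $e^{CN}$, by Hadamard's bound $|\Delta|\le N^{N/2}$ and Dyson's integral $\Gamma(1+\beta N/2)/\Gamma(1+\beta/2)^N$. The marginal density of the exterior data is below $e^{-N}$ with probability at most $e^{-N}$.

By property 3 and superadditivity of relative entropy, the one-particle densities have bounded entropy, so they are uniformly integrable. With property 2, this gives (H2). Condition (H1) is automatic.

Let Θ′ be an independent copy of Θ. By Lemma 1,
$$
4\ell^4\ge1-|\mathbb Ee^{i\Theta}|^2=\mathbb E[1-\cos(\Theta-\Theta')]\ge\mathrm{Var}\,\Theta-C_\beta\ell^4 .
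$$
The function $2\arctan(\ell x)-\ell x$ is nondecreasing on $[-1,1]$, so association gives $\mathrm{Var}\,\Theta\ge\ell^2\,\mathrm{Var}\sum_ix_i$. Hence $\mathrm{Var}\sum_ix_i\le(4+C_\beta)\ell^2$, which is at most ε for small ℓ. ∎

## IV. Applications to rough and discrete β-ensembles

To apply Theorem 1 we need a lower bound on the mean density. The measure $\mathbb E\sum_i\delta_{\lambda_i}$ has density
$$
r_N(x)=Z_{N-1}(|\cdot-x|^\beta\nu_N)\,/\,Z_N(\nu_N)
$$
with respect to $\nu_N$. For $\beta=2$ this is the reciprocal of the Christoffel function. One half of its variational characterization survives for $\beta<2$.

**Lemma 7.** *If $0<\beta\le2$ and $Q\ne0$ is a polynomial of degree less than $N$, then $r_N(x)\ge|Q(x)|^\beta\big/\int|Q|^\beta d\nu_N$.*

*Proof.* For $F$ antisymmetric in $n$ variables, put $\|F\|^\beta=\frac1{n!}\int|F|^\beta d\nu_N^{\otimes n}$. Define
$$
(Q\wedge F)(x_1,\dots,x_N)=\sum_i(-1)^{i-1}Q(x_i)\,F(x_1,\dots,\hat x_i,\dots,x_N).
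$$
Then $\|Q\wedge F\|\le\|Q\|\,\|F\|$ for any function $Q$. For $\beta\le1$ this follows from subadditivity of $t^\beta$. For $\beta=2$ it is the norm bound for a fermionic creation operator. For $1<\beta<2$ it follows by bilinear Riesz–Thorin interpolation, since antisymmetrization is a contraction on every $L^p$.

Take $F=\Delta(x,\cdot)$. Lagrange interpolation gives $Q\wedge F=Q(x)\Delta$, and the claim follows. ∎

Let $V$ be continuous on Λ, let μ be its equilibrium measure, and put $U(z)=\int\log|z-t|\,d\mu(t)$. We assume:

**(V)** The measure μ has a density $\rho\in L^p$ for some $p>1$, and $\rho>0$ a.e. on $[a,b]$. After adding a constant to $V$, we have $V=U$ on $[a,b]$ and $V>U$ on $\Lambda\setminus[a,b]$.

No differentiability or off-criticality is required. In Appendix B we prove the following under (V). For a.e. $x_0\in[a,b]$ and any points $x=x_0+O(1/N)$, there are polynomials $Q\neq0$ of degree less than $N$ with
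$$
|Q(t)|^\beta e^{-\beta NU(t)}\le\frac{C}{(1+N|t-x|)^2}\,|Q(x)|^\beta e^{-\beta NU(x)}\qquad(t\in\mathbb R),\tag{15}
$$
where $C$ does not depend on $N$. Below, $\chi_N$ denotes any uniformly bounded sequence of real Borel functions.

### A. Measurable weights

**Corollary 8.** *Let $0<\beta<2$ and assume (V). Let ν be any finite measure on Λ whose absolutely continuous part has density $\nu'>0$ a.e. on $[a,b]$. Then the conclusions of Theorem 1 hold for $d\nu_N=e^{-\beta NV+\chi_N}d\nu$.*

*Proof.* Lemma 7 and (15) give, for a.e. $x\in[a,b]$ and large $N$,
$$
\bar\rho_N(x)\ge\frac{c(x)\,\nu'(x)}{N\int(1+N|t-x|)^{-2}d\nu(t)},\qquad c(x)>0.
$$
The denominator is at most a constant times the maximal function of ν, which is finite a.e. Fatou's lemma gives (H2).

For (H1), note first that the empirical measure converges to μ, by the usual large deviation argument [26]. Its upper bound uses only that ν is finite. Its lower bound on $Z_N$ follows from Jensen's inequality with trial densities proportional to $\rho\,\mathbf 1\{\nu'>\delta\}$, which tend to ρ in $L^p$.

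Now fix $\delta>0$ and condition on $N-1$ particles whose empirical measure is close enough to μ. Then $N^{-1}\sum_j\log|x-\lambda_j|$ is at most $U+\delta$ on Λ. It is at least $U-\delta$ on a subset of $[a,b]$ whose ν-measure is bounded below, because potentials converge in $L^1$. For small δ, the last particle therefore lies outside $[a-\varepsilon,b+\varepsilon]$ with probability at most $e^{-cN}$. A union bound gives (H1). ∎

For $V=0$ and $\Lambda=[a,b]$, the measure μ is the arcsine law and (V) holds. So, for $\beta<2$, *the central limit theorem holds for every fixed measure on $[a,b]$ with $\nu'>0$ a.e.* This is exactly Rakhmanov's class, and the case $\beta=2$ is in [12].

### B. The Coulomb gas on a lattice

**Corollary 9.** *Let $0<\beta<2$, assume (V), and let ϑ be a constant with $\rho<\vartheta$ a.e. Then the conclusions of Theorem 1 hold for*
$$
\nu_N=\sum_{x\in\Lambda\cap(\vartheta N)^{-1}\mathbb Z}e^{-\beta NV(x)+\chi_N(x)}\,\delta_x .
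$$

*Proof.* The law of large numbers and (H1) follow as before. The lower bound on $Z_N$ now comes from the quantiles of μ, rounded to distinct sites. The lower bound $U-\delta$ holds at every vacant site, because the sites are $(\vartheta N)^{-1}$ apart. There is a vacant site in $[a,b]$, because $\vartheta(b-a)>1$.

Let $p_N(x_0)$ be the occupation probability of the site nearest to $x_0$. Lemma 7 and (15) give $\liminf p_N>0$ a.e. on $[a,b]$. The law of large numbers gives $1-p_N\to1-\rho/\vartheta>0$ weak-$*$. Every set of positive measure contains a subset of positive measure on which $p_N\ge c>0$ for all large $N$. Hence (H2′) holds. ∎

For example, take $V=x^2/4$, $\Lambda\supset[-2,2]$ and $\vartheta\ge1/\pi$. For all $\beta<2$, the lattice gas then has the same limiting covariances as the continuous Gaussian ensemble, namely those tabulated in [1].

## V. Conclusions

For $\beta<2$, formula (2) and the Gaussian limit follow from the one-cut conditions (H1) and (H2) alone, whatever the external field. For $\beta\ge2$ they do not, because a microscopic periodic field can almost freeze the macroscopic fluctuations.

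Several questions remain. We have obtained no rate of convergence. For several cuts, the arguments of Subsections III.B and III.C should lead to Jacobi matrices on the isospectral torus, and we expect the theta function formulae of [7] to hold for arbitrary weights when $\beta<2$. Finally, the weights in Theorem 2 depend on $N$. It would be interesting to know whether, for every $\beta>2$, formula (2) already fails for a fixed weight that is positive almost everywhere.

## Appendix A: Proof of Proposition 5

We choose constants $c$, $K\ge1/c$, $L$ and $\varepsilon'$, in this order. Put $h=K/N$ and $n=h/\eta\ge K$. Cut the line into windows $I$ of length $h$. Each window contains at most $2n$ sites.

Define $g_N=n^{-1}\sum_{x\in I\cap S}q_x$ on $I$. Then $0\le g_N\le2$ and $g_N\to g$ weakly. The windows with $g_N<4c$ contribute at most $16c$ to the integral in the proposition. From now on $I$ is one of the other windows.

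### 1. Finding a particle that can move

The window contains at least $2cn$ sites with $q_x\ge c$. Order them by the deterministic quantity
$$
v(x)=\nu(\{x\})\exp\big(\beta\,\mathbb E\log|P(x+ih)|\big).
$$
Split them into a lower half $S^-$ and an upper half $S^+$, each with at least $cn/2$ sites. Put
$$
D(x)=\log|P(x+ih)|-\mathbb E\log|P(x+ih)|,\qquad\psi(y)=\frac12\sum_{x\in\omega}\log\Big(1+\frac{h^2}{(y-x)^2}\Big).
$$
Let $E_I$ be the event that all of the following hold:

1. $S^-$ contains a particle.
2. $S^+$ contains at least $c^2n/4$ vacant sites.
3. The oscillation of $D$ on $I$ is at most $L$.
4. The sum of ψ over the vacant sites of $I$ is at most $Ln$.
5. $I$ contains at most $L$ particles.

The mean number of particles in $S^-$ is at least $c^2K/2$, and the mean number of vacancies in $S^+$ is at least $c|S^+|$. By (4) and Chebyshev's inequality, conditions 1 and 2 fail with probability at most $C/(c^3K)$. By the bound on $\mathrm{Var}\,s$, condition 3 fails with probability at most $C/L$.

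Since $S$ is η-separated, the sum of ψ over all vacant sites is at most $\pi Nn$. So conditions 4 and 5 fail in at most $(\pi+1)N/L$ windows. Altogether,
$$
\sum_Ih\,\mathbb P(E_I^c)\le C\Big(\frac1{c^3K}+\frac KL\Big).\tag{A1}
$$

If $I$ is not empty, tag one of its particles $x_*$ uniformly at random, independently of $X_0$. Let $\omega'=\omega\setminus\{x_*\}$. Given ω′, the tagged particle has the law
$$
\pi(y)\propto\nu(\{y\})\prod_{x\in\omega'}|y-x|^\beta,\qquad y\in I .
$$
For a vacant site $y\in I$ we have
$$
\prod_{x\in\omega'}|y-x|\ge\frac{|P(y+ih)|e^{-\psi(y)}}h,\qquad\prod_{x\in\omega'}|x_*-x|\le\frac{|P(x_*+ih)|}h .
$$
On $E_I\cap\{x_*\in S^-\}$, at least $c^2n/8$ vacant sites of $S^+$ have $\psi\le8L/c^2$. Each of them has $v(y)\ge v(x_*)$. Hence, with $L_1=e^{\beta L(1+8/c^2)}$, the following event occurs:
$$
F=\{\text{at least }c^2n/8\text{ sites }y\ne x_*\text{ of }I\text{ have }\pi(y)\ge\pi(x_*)/L_1\}.
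$$

### 2. The observed field does not locate it

If $N\eta$ is constant, put $B=I\cap S$. If $N\eta\to0$, put $B=\{y\in I\cap S:\pi(y)\le8L_1/(c^2n)\}$. In both cases $F$ implies $x_*\in B$.

Let $\tilde\pi$ be the conditional law of $x_*$ given $X$, ω′ and $\mathbf 1\{x_*\in B\}$. Put
$$
\Xi=h^{-2}\sum_y\tilde\pi(y)(y-x_*)^2,
$$
with $\Xi=0$ if $I$ is empty. We claim that for every $\varepsilon'>0$ there is $\delta'>0$ such that, for large $N$ and uniformly in $I$,
$$
\mathbb P(F,\ \Xi<\delta')\le3\varepsilon'.\tag{A2}
$$
On $\{x_*\in B\}$, the Cameron–Martin formula gives
$$
\tilde\pi(y)\propto\mathbf 1_B(y)\,\pi(y)\,e^{\gamma X_0(\sigma_y)}\max\{|y-x_*|,\eta/2\}^{-\gamma^2}.
$$

Suppose first that $N\eta$ is constant. Then $n$ is constant. On $F$, take the leftmost site $y\ne x_*$ with $\pi(y)\ge\pi(x_*)/L_1$. The variable $X_0(\sigma_y-\sigma_{x_*})$ has variance at most $2\log2n$. So $\tilde\pi(y)/\tilde\pi(x_*)$ is bounded below in probability. Since all sites other than $x_*$ are at distance at least $h/n$ from it, (A2) follows.

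Suppose now that $N\eta\to0$, so that $n\to\infty$. We use the fractional moment argument for subcritical multiplicative chaos. The event $\{x_*\in B,\ \pi(B)<\varepsilon'\}$ has probability at most $\varepsilon'$. We may therefore condition on ω′ and on $x_*\in B$, and assume that $\pi_B=\pi(\cdot\mid B)$ satisfies $\pi_B(y)\le C/n$.

Let $\sigma_I$ be uniform on the circle of radius $2h$ about the centre of $I$. The field $Z(y)=X_0(\sigma_y-\sigma_I)$ has covariance $\mathcal C(y,y')=\log\big(2h/\max\{|y-y'|,\eta/2\}\big)$. The law $\tilde\pi$ is the normalization of
$$
\mathcal W(y)=\pi_B(y)\exp\Big(\gamma Z(y)+\gamma^2\mathcal C(y,x_*)-\frac{\gamma^2}2\mathcal C(y,y)\Big).
$$
The total mass $\mathcal W(B)$ is the likelihood ratio of $Z+\gamma\mathcal C(\cdot,x_*)$ with respect to $Z$, evaluated at the former. Hence $\mathbb P(\mathcal W(B)\le\varepsilon')\le\varepsilon'$.

It remains to bound the mass near $x_*$, so condition on $x_*$ as well. For $j\ge1$ with $h_j=2^{-j}h\ge\eta$, put
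$$
B_j=\big\{y\in B:\ h_j/2<\max\{|y-x_*|,\eta\}\le h_j\big\}.
$$
Let $Z_j$ be the average of $X_0$ on the circle of radius $2h_j$ about $x_*$, minus $X_0(\sigma_I)$. Its variance is $j\log2$, and so is its covariance with each $Z(y)$, $y\in B_j$. Since $\pi_B(B_j)\le C2^{-j}$,
$$
\mathbb E[\mathcal W(B_j)\mid Z_j]\le C\,2^{-j}\,2^{j\gamma^2/2}\,e^{\gamma Z_j}=C\,2^{-j\beta/2}e^{\gamma Z_j}.
$$
Jensen's inequality and $\gamma^2<2$ give $\mathbb E\,\mathcal W(B_j)^{\beta/4}\le C2^{-j\beta^2/16}$.

So for a large fixed $j_0$, the $\mathcal W$-mass within distance $h_{j_0}$ of $x_*$ exceeds $\varepsilon'/2$ with probability at most $\varepsilon'$. Outside the three exceptional events, $\tilde\pi$ puts at least half its mass farther than $h_{j_0}$ from $x_*$. This proves (A2).

### 3. Conclusion

For $z\in I+ih$ and $y,y'\in I$, we have $|(y-z)^{-1}-(y'-z)^{-1}|\ge|y-y'|/(2h^2)$. The law of total variance then gives
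$$
\tau(z)\ge\tfrac12\,\mathbb E[\Xi\mid X].
$$
On $E_I$, the leftmost particle in $S^-$ is tagged with probability at least $1/L$. So (A2) yields
$$
\mathbb P\big(\mathbb E[\Xi\mid\omega,X]<\delta'/L\big)\le\mathbb P(E_I^c)+3L\varepsilon' .
$$
By Markov's inequality, $\mathbb P\big(\tau(z)<\delta'/(4L)\big)$ is at most twice the right side.

Take $\delta=\delta'/(4L)$ and sum over the windows using (A1). The integral in Proposition 5 is then at most
$$
C\Big(c+\frac1{c^3K}+\frac KL+L\varepsilon'\Big),
$$
with $C$ depending only on β. This is less than ε for a suitable choice of the constants. ∎

## Appendix B: Proof of (15)

Let $x_0$ be a Lebesgue point of ρ with $\rho(x_0)>0$, and such that $\int_{|t-x_0|<r}\rho^p\le Cr$ for all $r$. Almost every point of $[a,b]$ qualifies.

Let $t_j$ be the $(j-\frac12)/N$ quantile of μ. Put $Q_0(z)=\prod_{j=1}^N(z-t_j)$ and $H=\log|Q_0|-NU$. The distribution functions of $\sum_j\delta_{t_j}$ and $N\mu$ differ by at most one, so integration by parts gives $|\nabla H(z)|\le\pi/\mathrm{Im}\,z$.

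Let $Q$ be $Q_0$ with the $k$ zeros nearest to $x$ removed, where $k$ is a large constant. The removed zeros lie within $C_k/N$ of $x$. For $l>k$, the $l$th nearest zero is at distance at least $cl/N$. Put $z_0=x+i/N$. Since $U(x)\le U(z_0)$, we get
$$
|Q(x)|e^{-NU(x)}\ge c\,|Q(z_0)|e^{-NU(z_0)}\ge c'N^ke^{H(z_0)}.\tag{B1}
$$

For real $t$ put $R=1+N|t-x|$, $y=R^{-1/(p-1)}$ and $z=t+iy/N$. The gradient bound gives $H(z)\le H(z_0)+C_p\log2R$, where $C_p$ depends only on $p$. Moreover,
$$
N\big(U(z)-U(t)\big)=\frac12\int\log\Big(1+\frac{y^2}{s^2}\Big)\rho\Big(t+\frac sN\Big)\,ds\le Cy^{1-1/p}R^{1/p}+C\le C' .
$$
Here we used Hölder's inequality on $|s|\le2R$ and a dyadic decomposition on $|s|>2R$.

Since $Q$ has real zeros, $|Q(t)|\le|Q(z)|$. Each removed zero is at distance at least $c_kR/N$ from $z$. Hence
$$
|Q(t)|e^{-NU(t)}\le CN^kR^{C_p-k}e^{H(z_0)} .
$$
Comparing with (B1) and taking $k\ge C_p+2/\beta$ proves (15). ∎
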